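# Non-isotopic symplectic forms on surfaces of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed Kähler surface of negative sectional curvature carries infinitely many cohomologous, formally homotopic symplectic forms, no two of which are joined by a path of symplectic forms. This applies to all compact ball quotients, including the fake projective planes. We also show that uniqueness up to isotopy fails on every product of two closed surfaces of positive genus.

## 1. Introduction

For a closed 4-manifold $X$ and $a\in H^2(X;\mathbb R)$, let $\mathcal S_a$ be the space of symplectic forms in the class $a$. Two symplectic forms are called:

- *isotopic* if they are joined by a path in some $\mathcal S_a$;
- *homotopic* if they are joined by a path of symplectic forms;
- *formally homotopic* if they are joined by a path of nondegenerate forms.

Whether $\mathcal S_a$ can be disconnected is Problem 2(a) of McDuff–Salamon [MS]. The best previous results are the following.

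- Lin, Wu, Xie and Zhang [LWXZ] gave the first closed examples. On an irrational ruled surface there are infinitely many cohomologous, formally homotopic, pairwise non-homotopic forms.
- Lou and Zhang [LZ] found infinitely many isotopy classes on $T^4$, and at least two on certain bielliptic surfaces.
- Relative to the boundary, there are examples on $S^1\times D^3$ (Wang [W]) and on $D^4$ (Kang–Park–Taniguchi [KPT]).

The closed examples have Kodaira dimension $-\infty$ or $0$, and the proofs use a ruling by spheres or a group of translations. To my knowledge, no example of positive Kodaira dimension, and none with $b_1=0$, was known. Our main theorem concerns manifolds with no essential spheres and no circle actions.

**Theorem A.** *Let $(X,\omega)$ be a closed Kähler surface whose metric has negative sectional curvature. Let $V$ be an arbitrarily thin tubular neighbourhood of an embedded closed geodesic. There are diffeomorphisms $f_1,f_2,\dots$ supported in $V$ with the following property. For every symplectic form $\omega'$ homotopic to $\omega$, the forms $f_k^*\omega'$ are cohomologous and formally homotopic, but pairwise non-homotopic. In particular, $\mathcal S_{[\omega']}$ has infinitely many components.*

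A shortest closed geodesic is embedded, so $V$ exists. The theorem covers all compact complex hyperbolic surfaces and the Mostow–Siu surfaces [MoS]. These are minimal surfaces of general type. Among them are the fake projective planes, which have the rational homology of $\mathbb{CP}^2$.

A separate argument treats products.

**Theorem B.** *Let $F$ and $B$ be closed connected oriented surfaces of positive genus, and let $\omega$ be a product symplectic form on $F\times B$.*

1. *There is a diffeomorphism $f$ supported in a ball such that $f^*\omega$ is not isotopic to $\omega$.*
2. *If $B$ is a torus, then $\mathcal S_{[\omega]}$ has infinitely many components.*

The case $F=B=T^2$ is due to [LZ]. Together with the earlier results, we obtain:

**Corollary.** *In every Kodaira dimension there is a minimal Kähler surface for which some $\mathcal S_a$ has infinitely many components. Uniqueness up to isotopy fails on every product of two closed oriented surfaces, except possibly $S^2\times S^2$.*

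We do not settle the simply connected case. Nor do we produce cohomologous forms that are not diffeomorphic.

**Method.** Budney and Gabai [BG] detect diffeomorphisms of hyperbolic 4-manifolds by lifting them to a cover that compactifies to $S^1\times D^3$. For mapping class groups in variable negative curvature, see also [N]. We prove that this invariant vanishes whenever $f^*\omega$ is homotopic to $\omega$.

To do so, we cut off a path of symplectic forms near the boundary of a very large tube. We then fill two boundary spheres by holomorphic discs, following Eliashberg [E1]. This produces moving 3-balls, whose final position must be controlled. The cutoff destroys the maximum principle in a collar at radius $R$, but only by an error of size $e^{-\epsilon R}$. Negative curvature shows that this error is amplified at most by the *logarithm* of the area of a disc, which is $O(R)$.

## 2. Results used

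Put $W=S^1\times D^3$. A subscript $\partial$ means that the boundary is fixed; for diffeomorphisms we fix a neighbourhood of it. We write $d^c_J\psi=-d\psi\circ J$.

**(R1)** (Budney–Gabai [BG, Theorem 1.1 and its proof].) The barbell diffeomorphisms $\delta_k$ generate a free abelian subgroup of infinite rank in $\pi_0\mathrm{Diff}_\partial(W)$ which injects into $\pi_0\mathrm{Homeo}_\partial(W)$.

Call a sphere in a contact 3-manifold *standard* if its characteristic foliation has exactly two singular points, both nondegenerate and elliptic. In a strictly pseudoconvex boundary, this means that it has exactly two complex points, both elliptic.

**(R2)** ([E1], [E2], [Gi].) The boundary of a Stein domain of complex dimension two is tight. Every embedded sphere in a tight contact 3-manifold can be made standard by an isotopy inside any given neighbourhood of it.

**(R3)** (Filling by discs: [G1], [E1], [Y], [GS]; see [KW] for smoothness at the elliptic points.) Let $U$ be a compact 4-manifold with an almost complex structure $J$ tamed by an exact symplectic form. Suppose that $J$ is integrable near $\partial U$ and that $\partial U$ is strictly pseudoconvex. Then every standard sphere $S\subset\partial U$ bounds a smoothly embedded 3-ball $\Sigma$ with $\Sigma\cap\partial U=S$. Apart from the two elliptic points, $\Sigma$ is a disjoint union of embedded $J$-holomorphic discs with boundary on $S$.

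This ball is transverse to $\partial U$. Along the boundaries of the discs this is Hopf's lemma. At an elliptic point $p$, suppose that a strictly plurisubharmonic defining function of $U$ were critical on $\Sigma$. Its Hessian would vanish on $T_pS$, so its leafwise Laplacian would vanish at $p$. This is impossible.

**(R4)** (Local Gromov compactness [Fi].) Let $J_n\to J$ smoothly on an open manifold. A sequence of proper $J_n$-holomorphic curves of bounded area and genus has a subsequence converging to a $J$-holomorphic curve with positive integer multiplicities. The convergence holds as currents and locally in the Hausdorff sense.

We also use positivity of intersections, Alexander's trick, and Brown's theorem [Br] that a locally flat 3-sphere in $\mathbb R^4$ bounds a topological ball.

The next two results are needed only for Theorem B.

**(R5)** ([G1], [M].) Let $F$ have positive genus and let $J$ be tamed by a product form on $F\times S^2$. The $J$-spheres in the class $[\mathrm{pt}\times S^2]$ are the fibres of a smooth fibration, which depends smoothly on $J$.

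**(R6)** ([KPT].) There is a surjective homomorphism $\pi_0\mathrm{Diff}^+(S^4)\to\mathbb Z/2$. It is nonzero on a diffeomorphism supported in a ball.

## 3. The invariant

In Sections 3–6, $(X,J_0,g,\omega)$ is a closed Kähler surface, scaled so that its curvature lies in $[-b^2,-1]$. Fix an embedded closed geodesic $\gamma$.

Let $\widetilde\gamma$ be a lift of $\gamma$ to the universal cover $\widetilde X$, and let $T$ generate its stabilizer. Put $N=\widetilde X/\langle T\rangle$. The normal exponential map identifies $N$ with $S^1\times\mathbb R^3$. Adding an endpoint to each radial ray gives a compactification $\overline N\cong W$.

Let $r$ be the distance to $\widetilde\gamma$. Let $\theta:\widetilde X\to\mathbb R$ be the nearest-point projection to $\widetilde\gamma$, normalized by $\theta\circ T=\theta+1$. On $N$ it takes values in $\mathbb R/\mathbb Z$. Hessian comparison gives

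$$\tanh r\,(g-dr^2)\le\nabla^2r\le b\coth(br)\,(g-dr^2).\tag{1}$$

Thus radial projection from the level $r$ to the level $r'<r$ multiplies lengths by at most $\cosh r'/\cosh r$. In particular,

$$|d\theta|\le Ce^{-r}.\tag{2}$$

It also follows that a homeomorphism of $N$ with bounded displacement extends by the identity on $\partial\overline N$. The same holds for an isotopy with uniformly bounded displacement.

Let $f\in\mathrm{Diff}(X)$ be homotopic to the identity. Since $\pi_1X$ has trivial centre, $f$ has a unique lift $\widetilde f$ commuting with all deck transformations. This lift has bounded displacement and bounded derivatives. It therefore induces $\bar f\in\mathrm{Homeo}_\partial(\overline N)$. We obtain a homomorphism

$$\beta(f)=[\bar f]\in\pi_0\mathrm{Homeo}_\partial(W).$$

**Theorem 3.1.** *If $f$ is homotopic to the identity and $f^*\omega$ is homotopic to $\omega$, then $\beta(f)$ is trivial.*

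We prove this in Section 6. We first deduce Theorem A.

**Proof of Theorem A.** Identify the tube $V$ with $W$ using the same normal framing as for $\overline N$. For $h\in\mathrm{Diff}_\partial(W)$, let $f_h$ be its extension to $X$ by the identity. The lift $\widetilde h$ to $\mathbb R\times D^3$ that fixes the boundary has bounded displacement. Linear interpolation shows that $h$ is homotopic to the identity rel boundary. Hence $f_h$ is homotopic to the identity.

As in [BG], we have $\beta(f_h)=[h]$. Indeed, $N$ contains only one closed geodesic. So the preimage of $V$ in $N$ consists of one copy of $V$ and of copies of $\mathbb R\times D^3$. On each of the latter, apply the isotopy
$$x\mapsto t\,\widetilde h(x/t),\qquad 1\ge t>0,$$
where $\widetilde h$ is extended by the identity to $\mathbb R^4$. It converges to the identity as $t\to0$. These isotopies have uniformly bounded displacement, so together they extend to $\overline N$. Only the central copy of $h$ remains, and radial expansion identifies its class with $[h]$.

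Next, $h\mapsto[Dh]$ is a homomorphism from $\pi_0\mathrm{Diff}_\partial(W)$ to the finitely generated group
$$[W/\partial W,\,GL_4^+]\cong\pi_3SO(4)\oplus\pi_4SO(4).$$
By (R1), its kernel contains elements $h_1,h_2,\dots$ with distinct classes in $\pi_0\mathrm{Homeo}_\partial(W)$. Put $f_k=f_{h_k}$. Both $h_k$ and $Dh_k$ are homotopic to the identity rel boundary. Hence $f_k^*\omega'$ is cohomologous and formally homotopic to $\omega'$.

Suppose that $f_k^*\omega'$ and $f_l^*\omega'$ are homotopic. Then $(f_kf_l^{-1})^*\omega$ is homotopic to $\omega$. Theorem 3.1 gives $[h_k]=[h_l]$, so $k=l$. ∎

We will prove triviality of $\bar f$ by the following criterion. Fix disjoint smooth spheres $S_1,S_2\subset\partial W$, each isotopic to $\mathrm{pt}\times S^2$. An *$i$-wall* is a properly embedded, locally flat 3-ball in $W$ with boundary $S_i$. Two 1-walls are *adjacent* if some 2-wall is disjoint from both. Let $\sim$ be the equivalence relation generated by adjacency.

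**Lemma 3.2.** *If $k\in\mathrm{Homeo}_\partial(W)$ and $k(\Delta)\sim\Delta$ for some 1-wall $\Delta$, then $k$ is isotopic to the identity rel boundary.*

**Proof.** Cutting $W$ along a wall gives the region of $\mathbb R\times D^3\subset\mathbb R^4$ between two consecutive lifts of that wall. Its boundary is a locally flat 3-sphere, so it is a ball by Brown's theorem. Likewise, a 1-wall and a disjoint 2-wall cut $W$ into two balls.

Let $\Delta_0,\Delta_1$ be 1-walls disjoint from a 2-wall $\Delta'$. Let $\varphi:\Delta_0\to\Delta_1$ be any homeomorphism fixing the boundary. Extend $\varphi$ by the identity on $\partial W\cup\Delta'$, and then over the two complementary balls by coning. The resulting homeomorphism of $W$ is isotopic to the identity rel boundary, by Alexander's trick in $W$ cut along $\Delta'$.

Apply this along a chain of adjacencies from $\Delta$ to $k(\Delta)$. Choosing the last $\varphi$ suitably, we obtain $k'$ isotopic to the identity with $k'|_\Delta=k|_\Delta$. Then $k'^{-1}k$ fixes $\partial W\cup\Delta$ pointwise. Alexander's trick in $W$ cut along $\Delta$ finishes the proof. ∎

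## 4. Barriers and boundary spheres

Write $d^c=d^c_{J_0}$. The letters $c$ and $C$ denote positive constants which may change from line to line. They never depend on the radius $R$ introduced below. The barriers in the next lemma are modelled on those of Anderson–Schoen [AS].

**Lemma 4.1.** *There are $\epsilon\in(0,1)$ and smooth functions $\rho,\psi_+,\psi_-$ on $\widetilde X$ with the following properties.*

(a) *The function $\rho$ is $T$-invariant. The difference $\rho-r$ and each derivative $\nabla^k\rho$, $k\ge1$, are bounded. Moreover $dd^c\rho\ge c\,\omega$, and $\partial_r\rho\ge\frac12$ for large $r$.*

(b) *The functions $\psi_\pm$ are plurisubharmonic, and*
$$|\psi_\pm\mp\theta|+|\nabla\psi_\pm|+|\nabla^2\psi_\pm|\le Ce^{-\epsilon r}.$$

**Proof.** The function $\rho_0=\log\cosh r$ is smooth. By (1), it has bounded gradient and bounded nonnegative Hessian, and the trace of this Hessian on any 2-plane is at least $\tanh^2r$. Along $\widetilde\gamma$ the Hessian is the normal part of $g$, whose trace on any 2-plane is at least $1$. So these traces have a uniform positive lower bound. Since $g$ is Kähler,
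$$dd^c\rho_0(v,J_0v)=\nabla^2\rho_0(v,v)+\nabla^2\rho_0(J_0v,J_0v)\ge c|v|^2 .$$

To control higher derivatives we use the Greene–Wu smoothing [GW],
$$M_\tau\varphi(x)=\int_{T_x\widetilde X}\varphi(\exp_xv)\,k_\tau(|v|)\,dv .$$
Here $k_\tau$ is a smooth radial probability density supported in $|v|<\tau<1$. This operator commutes with deck transformations, preserves constants, and has a smooth kernel. Since $X$ is compact,
$$|\nabla^kM_\tau\varphi|(x)\le C_{k,\tau}\operatorname{osc}_{B(x,1)}\varphi\qquad(k\ge1).\tag{3}$$

If $x(t)$ is a unit-speed geodesic and $v(t)$ is parallel with $|v|<\tau$, the curve $\exp_{x(t)}v(t)$ has acceleration $O(\tau)$. Its velocity is within $O(\tau)$ of the parallel translate of $\dot x$. So the gradient and Hessian of $M_\tau\rho_0$ are, up to a uniform error $O(\tau)$, averages of parallel translates of those of $\rho_0$. For a fixed small $\tau$, the function $\rho=M_\tau\rho_0$ therefore satisfies (a).

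For small $\epsilon$,
$$dd^c(-e^{-\epsilon\rho})=\epsilon e^{-\epsilon\rho}\,(dd^c\rho-\epsilon\,d\rho\wedge d^c\rho)\ge c\,e^{-\epsilon r}\omega .$$
By (2) and (3), the difference $M_\tau\theta-\theta$ and the first two derivatives of $M_\tau\theta$ are $O(e^{-r})$. Hence $\psi_\pm=\pm M_\tau\theta-Ae^{-\epsilon\rho}$ satisfies (b) for a large constant $A$. ∎

For large $R$, the set $U_R=\{\rho\le R\}\subset N$ is a Stein domain. Each radial ray meets its boundary once, transversally. Put $c_1=0$ and $c_2=\frac12$.

**Lemma 4.2.** *For all large $R$ there are standard spheres $S_1^R,S_2^R\subset\partial U_R$, isotopic to level spheres of $\theta$, such that*
$$|\theta-c_i|\le\tfrac18\ \text{ on }S_i^R,\qquad \operatorname{Area}(S_i^R)\le e^{CR}.$$

**Proof.** Let $\alpha=d^c\rho$, and define $Z$ by $\iota_Zd\alpha=\alpha$. By Lemma 4.1(a), $d\rho(Z)=d\alpha(Z,J_0Z)\ge c$ outside a compact set. There the vector field $Y=Z/d\rho(Z)$ is bounded and has bounded covariant derivative. It satisfies
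$$d\rho(Y)=1,\qquad \mathcal L_Y\alpha=\alpha/d\rho(Z).$$
Its flow therefore carries $\partial U_{R_0}$ to $\partial U_R$ by a contactomorphism, which multiplies areas by at most $e^{C(R-R_0)}$. By (2), it changes $\theta$ by at most $Ce^{-R_0}$.

Fix $R_0$ so large that this last quantity is below $\frac1{16}$. By (R2), choose standard spheres in $\partial U_{R_0}$, isotopic to level spheres, on which $|\theta-c_i|<\frac1{16}$. Transport them by the flow. ∎

## 5. A maximum principle with logarithmic error

The next lemma combines the linear isoperimetric inequality with the classical level-set method (compare [T]).

**Lemma 5.1.** *Let $\Omega$ be a closed 2-form and $J$ an almost complex structure on $\widetilde X$. Assume that $|\Omega|,|J|\le K$ and $\Omega(v,Jv)\ge K^{-1}|v|^2$. Let $u:D^2\to\widetilde X$ be an embedded $J$-holomorphic disc. Let $w$ be a smooth function on $D^2$ with $dd^cw\ge-\delta\,u^*\Omega$, where $\delta>0$. Then*
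$$\max_{D^2}w\le\max_{\partial D^2}w+C_K\,\delta\,\log\Big(1+\int_{D^2}u^*\Omega\Big).$$

**Proof.** Give $D^2$ the conformal metric with area form $u^*\Omega$. It is comparable to $u^*g$, with constants depending only on $K$. In this metric $\Delta w\ge-\delta$.

Let $t$ be a regular value of $w$ with $\max_{\partial D^2}w<t<\max w$. Let $a(t)$ be the area of $D_t=\{w\ge t\}$, and let $\ell(t)$ be the length of $\partial D_t$.

In curvature at most $-1$, the geodesic cone over a loop of length $l$, with vertex on the loop, has area at most $\min(l,l^2)$. Since $\Omega$ is exact, $a(t)$ equals the integral of $\Omega$ over the cones on the components of $u(\partial D_t)$. Therefore $a\le C\min(\ell,\ell^2)$, and so
$$a(1+a)\le C\ell^2 .$$

The divergence theorem and the coarea formula give
$$\int_{\partial D_t}|\nabla w|=-\int_{D_t}\Delta w\le\delta\,a(t),\qquad \int_{\partial D_t}|\nabla w|^{-1}=-a'(t).$$
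By Cauchy–Schwarz, $\ell^2\le-\delta\,aa'$. Hence
$$1\le-C\delta\,\frac{d}{dt}\log\big(1+a(t)\big).$$
By Sard's theorem this holds for almost every $t$ in the interval. The function $\log(1+a)$ is nonincreasing, so integration proves the lemma. ∎

## 6. Proof of Theorem 3.1

Choose a smooth path of symplectic forms $\omega_t$ on $X$ from $\omega$ to $f^*\omega$. Choose compatible almost complex structures $J_t$ from $J_0$ to $J_1=f^*J_0$. Lift everything to $N$. Constants may now depend on $f$ and on these paths, but still not on $R$.

### Step 1. Cutting off the path

Let $P$ be the homotopy operator of the radial retraction of $N$ onto its core circle. A 2-form vanishes on a circle, so $dP\eta=\eta$ for every closed 2-form $\eta$. As observed by Gromov [G2], negative curvature makes such a primitive bounded. Indeed, (1) gives
$$|P\eta|\le\|\eta\|_\infty\int_0^r\frac{\cosh r'}{\cosh r}\,dr'\le\|\eta\|_\infty .$$
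Put $\lambda_t=P\omega_t$. Then $\dot\lambda_t=P\dot\omega_t$ is uniformly bounded.

Choose a smooth function $\kappa:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $s\in[0,1]$ define
$$t_s(x)=s\,\kappa\Big(\frac{R-\rho(x)}L\Big),\qquad J^s(x)=J_{t_s(x)}(x),$$
$$\Omega^s=d(\lambda_{t_s})=\omega_{t_s}+dt_s\wedge\dot\lambda_{t_s}.$$
The last term is $O(1/L)$. Fix $L$ so large that, for all $R$ and $s$,
$$\Omega^s(v,J^sv)\ge c|v|^2,\qquad|\Omega^s|+|J^s|+|\nabla J^s|\le C.\tag{4}$$
By construction:

- $J^0=J_0$ everywhere;
- $(\Omega^s,J^s)=(\omega,J_0)$ on $\{\rho\ge R-L\}$;
- $J^1=\bar f^{\,*}J_0$ on $\{\rho\le R-2L\}$.

By (R3), the sphere $S_i^R$ bounds a ball $\Sigma_i^s\subset U_R$ filled by $J^s$-holomorphic discs. The boundary of such a disc $u$ is an embedded circle, which bounds a disc in $S_i^R$. Since $\Omega^s$ is exact, Stokes' theorem gives
$$\int u^*\Omega^s\le\operatorname{Area}(S_i^R)\le e^{CR}.\tag{5}$$

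Let $\overline\Sigma_i^s\subset\overline N$ be the union of $\Sigma_i^s$ with the closed outward radial rays from $S_i^R$. It is locally flat, because $\Sigma_i^s$ is transverse to $\partial U_R$. Its boundary does not depend on $s$. Thus $\overline\Sigma_i^s$ is an $i$-wall in the sense of Section 3.

### Step 2. The walls $\overline\Sigma_1^0$ and $\overline\Sigma_1^1$ are equivalent

Fix $R$ and $s$. We claim that $\Sigma_1^{s'}\cap\Sigma_2^s=\varnothing$ for all $s'$ sufficiently close to $s$, including $s'=s$.

Suppose not. Then there are $s_n\to s$ and discs $u_n$ of $\Sigma_1^{s_n}$ meeting $\Sigma_2^s$ at points $x_n\to x$. Their interiors are proper curves of bounded area in $N\setminus S_1^R$. By (R4), a subsequence converges there to a $J^s$-holomorphic curve $Q\subset U_R$ containing $x$.

The function $\rho$ is strictly plurisubharmonic near $\partial U_R$, so $Q$ cannot touch $\partial U_R\setminus S_1^R$. Hence $x$ lies in the interior of a disc $v$ of $\Sigma_2^s$, and $Q$ misses $\partial v$. By unique continuation, $Q\cap v$ is finite. Positivity of intersections gives $Q\cdot v>0$. Therefore $u_n\cdot v>0$ for large $n$.

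On the other hand, $H_2(U_R)=0$. So $u_n$ is homologous, with its boundary fixed, to a disc in $S_1^R$. That disc misses $v$, so $u_n\cdot v=0$. This contradiction proves the claim.

Thus $\overline\Sigma_1^{s'}$ and $\overline\Sigma_1^s$ are adjacent for $s'$ near $s$. Since $[0,1]$ is connected,
$$\overline\Sigma_1^0\sim\overline\Sigma_1^1.\tag{6}$$

### Step 3. Separation far from the core

Let $u$ be a disc of $\Sigma_1^1$. Lift it to $\widetilde X$ so that $|\theta|\le\frac18$ on its boundary, and put
$$w_\pm=\psi_\pm\circ\widetilde f\circ u .$$
On $\{\rho\le R-2L\}$, the functions $\psi_\pm\circ\widetilde f$ are $J^1$-plurisubharmonic. On the rest of $U_R$, their first and second derivatives are $O(e^{-\epsilon R})$. This follows from Lemma 4.1(b), since $\widetilde f$ has bounded displacement and derivatives. Using (4), we conclude that on the whole disc
$$dd^cw_\pm\ge-Ce^{-\epsilon R}\,u^*\Omega^1.$$

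On the boundary, $w_\pm\le\frac18+Ce^{-\epsilon R}$, by (2) and Lemma 4.1(b). Lemma 5.1 and (5) now give
$$w_\pm\le\tfrac18+CRe^{-\epsilon R}.$$
Consequently,
$$|\theta-c_1|\le\tfrac18+CRe^{-\epsilon R}+Ce^{-\epsilon r}\qquad\text{on }\bar f(\overline\Sigma_1^1).\tag{7}$$
On the images of the radial rays, (7) follows directly from (2).

The ordinary maximum principle for $\psi_\pm$ on the $J_0$-holomorphic discs of $\Sigma_2^0$ similarly gives
$$|\theta-c_2|\le\tfrac18+Ce^{-\epsilon R}+Ce^{-\epsilon r}\qquad\text{on }\overline\Sigma_2^0.\tag{8}$$

Choose $r_1$ with $Ce^{-\epsilon r_1}<\frac1{16}$. Then choose $R$ so large that $CRe^{-\epsilon R}<\frac1{16}$ and
$$\bar f^{-1}\{r\le r_1+1\}\subset\{\rho<R-2L\}.\tag{9}$$
In the region $\{r\ge r_1\}$, the walls $\bar f(\overline\Sigma_1^1)$ and $\overline\Sigma_2^0$ then lie in the disjoint slabs $\{|\theta-c_1|<\frac14\}$ and $\{|\theta-c_2|<\frac14\}$.

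### Step 4. Separation near the core

Let $u$ be a disc of $\Sigma_1^1$ and $v$ a disc of $\Sigma_2^0$. Choose $r_2\in(r_1,r_1+1)$ so that $\bar f(u)$ and $v$ are transverse to $\{r=r_2\}$. By (9), their parts in the tube $\{r\le r_2\}$ are both compact $J_0$-holomorphic curves, with boundary on $\{r=r_2\}$ and no closed components.

By Step 3, their boundaries lie in two disjoint regions of $\{r=r_2\}$, each diffeomorphic to $(0,1)\times S^2$. Each boundary is null-homologous in its region, and the tube has $H_2=0$. So the two curves have intersection number zero. They share no component, since their boundaries are disjoint. By positivity of intersections, they are disjoint.

We have proved that
$$\bar f(\overline\Sigma_1^1)\cap\overline\Sigma_2^0=\varnothing .$$
By Step 2, $\overline\Sigma_1^0$ is also disjoint from $\overline\Sigma_2^0$. Together with (6), this gives
$$\bar f(\overline\Sigma_1^1)\sim\overline\Sigma_1^0\sim\overline\Sigma_1^1 .$$
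Lemma 3.2 shows that $\beta(f)$ is trivial. This proves Theorem 3.1, and with it Theorem A. ∎

## 7. Products of surfaces

Let $F$, $B$ and $\omega$ be as in Theorem B. Give $B$ a metric of constant curvature inducing its area form, and fix a small round disc $D\subset B$. Put
$$G=\pi_0\mathrm{Diff}_c(F\times\mathbb R^2)\cong\pi_0\mathrm{Diff}_\partial(F\times D).$$
This group is abelian, since supports can be moved apart. For $h\in\mathrm{Diff}_\partial(F\times D)$, let $f_h$ be its extension to $F\times B$ by the identity.

**Proposition 7.1.** *If $f_h^*\omega$ is isotopic to $\omega$, then $[h]\in\chi(B)\,G$.*

**Proof of Theorem B, assuming Proposition 7.1.** Embed $F\times\mathbb R^2$ in $S^4$. By (R6), we get a homomorphism $G\to\mathbb Z/2$ which is nonzero on a diffeomorphism $h$ supported in a ball. Since $\chi(B)$ is even, $[h]\notin\chi(B)G$. This proves (1).

For (2), embed $F$ in $S^1\times D^2$ so that some simple closed curve on $F$ goes once around $S^1$. Thickening gives embeddings $W\subset F\times\mathbb R^2\subset W$. Their composite is a tubular neighbourhood of a circle isotopic to the core. Hence $\pi_0\mathrm{Diff}_\partial(W)$ injects into $G$. This subgroup is infinite by (R1), and its elements act trivially on $H^2(F\times B)$. When $\chi(B)=0$, Proposition 7.1 shows that they give pairwise non-isotopic forms. ∎

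**Proof of Proposition 7.1.** By Moser's theorem there is an isotopy $f_t$ from $f_0=f_h$ to a symplectomorphism $f_1$. Lift it to $\widetilde f_t$ on $F\times\widetilde B$, with $\widetilde f_0$ the identity outside the lifts of $F\times D$. These maps commute with the deck group.

An oriented orthonormal frame $p$ of $\widetilde B$ determines an area-preserving diffeomorphism $e_p:\mathbb R^2\to\widetilde B$, namely the exponential map with a radial reparametrization. We also write $e_p$ for $\mathrm{id}_F\times e_p$.

Let $D'$ be a concentric disc slightly larger than $D$, and put $B_0=B\setminus\operatorname{int}D'$. Let $D_\eta\subset\mathbb R^2$ be a sufficiently small disc about $0$. Let $\mathcal E$ be the component of the inclusion $\iota$ in the space of embeddings $F\times D_\eta\to F\times\mathbb R^2$.

The group $SO(2)$ acts on $\mathcal E$ by conjugation and fixes $\iota$. The frame bundle of $B$ thus has an associated $\mathcal E$-bundle, with a constant section $\iota$. The formula
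$$\sigma_t(p)=e_p^{-1}\,\widetilde f_t\,e_p\big|_{F\times D_\eta}$$
defines a homotopy of sections. The section $\sigma_0$ equals $\iota$ over $B_0$. Over $D'$ it therefore defines a class $\mathrm{sc}(h)\in\pi_2(\mathcal E,\iota)$.

**Step 1. The section $\sigma_1$ is homotopic to $\iota$.** We begin with a family version of the argument in [LWXZ, §7].

The surfaces $C_x=\sigma_1(x)(F\times0)\subset F\times T_xB$, for $x\in B$, are symplectic. Choose a disc bundle in $TB$ so large that its product with $F$ contains all of them in its interior. Compactify it to a bundle of symplectic spheres $S_x$. Choose tame structures $J_{x,t}$ on $F\times S_x$ which are products for $t=0$ and near $F\times\infty$, and for which $C_x$ is $J_{x,1}$-holomorphic.

Apply (R5). By positivity of intersections, $F\times\infty$ is a section of each resulting sphere fibration, and so is $C_x$ when $t=1$. Removing $F\times\infty$ gives an $\mathbb R^2$-bundle over $F\times B\times[0,1]$. It has the zero section over $t=0$ and the section given by the $C_x$ over $t=1$. Since the fibre is contractible, these extend to a smooth section.

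By fibrewise isotopy extension, $\sigma_1$ is therefore homotopic to a section $\sigma'$ with values in
$$\mathcal L=\{e\in\mathcal E:\ e(F\times0)=F\times0\}.$$

We claim that $\mathcal L$ is connected and aspherical, and that $\pi_1\mathcal L\to\pi_1\mathcal E$ is injective. By uniqueness of tubular neighbourhoods, we may replace $\mathcal L$ by its subspace of orthogonal bundle maps. Such a map extends to a compactly supported diffeomorphism of $F\times\mathbb R^2$, because it lies in the component of $\iota$. The extension preserves $F\times(\mathbb R^2\setminus\operatorname{int}D_\eta)$ and is the identity near infinity. So its restriction to $F\times\partial D_\eta$ is homotopic to the identity. It follows that
$$\mathcal L\simeq\mathrm{Diff}_0(F)\times S^1,$$
which has the homotopy type of a torus by [EE].

A loop of bundle maps that is null-homotopic in $\mathcal E$ extends to a loop of compactly supported diffeomorphisms. The loop traced by a point of $F\times\partial D_\eta$ is then null-homotopic in $F\times S^1$, as one sees by sliding the point towards infinity. This trace detects $\pi_1\mathcal L$, which proves the claim.

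Over $B_0$ the frame bundle is trivial, and $\sigma'$ is null-homotopic as a map to $\mathcal E$. By the claim, it is null-homotopic as a map to $\mathcal L$. Since $\pi_2\mathcal L=0$, we conclude that $\sigma'\simeq\iota$ over all of $B$.

**Step 2. The class $\mathrm{sc}(h)$ is divisible by $\chi(B)$.** By Step 1 there is a homotopy from $\iota$ to $\sigma_0$. In a trivialization over $B_0$, it gives a map from $B_0$ to the based loop space $\Omega\mathcal E$. The boundary of $B_0$ is a product of commutators, and each component of $\Omega\mathcal E$ has abelian fundamental group. So on $\partial B_0$ this map is homotopic to a constant $\ell\in\Omega\mathcal E$.

Passing to a trivialization over $D'$ twists by a loop in $SO(2)$ of degree $\pm\chi(B)$. In that trivialization, the boundary loop is homotopic to the $SO(2)$-orbit of $\ell$ traversed $\pm\chi(B)$ times. But this boundary loop is the image of $\mathrm{sc}(h)$ under the connecting isomorphism
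$$\pi_2(\mathcal E,\iota)\cong\pi_1(\Omega\mathcal E,\ell)$$
of the path fibration. This proves the divisibility.

**Step 3. A homomorphism $\pi_2\mathcal E\to G$ sends $\mathrm{sc}(h)$ to $\pm[h]$.** We use the classical device of unwrapping a circle factor, a version of which also underlies [LZ].

Let $\mathcal D$ be the group of compactly supported diffeomorphisms of $F\times\mathbb R^2$ that fix $F\times D_\eta$ pointwise. Isotopy extension gives a connecting homomorphism $\pi_2\mathcal E\to\pi_1\mathcal D$.

Lift a loop in $\mathcal D$ to the infinite cyclic cover $M\times\mathbb R$ of $F\times(\mathbb R^2\setminus\operatorname{int}D_\eta)$, where $M=F\times[\eta,\infty)$. Restricting to $M\times0$ gives a loop of embeddings, fixed on the boundary and outside a compact set. Extend it to a compactly supported isotopy $K_t$ rel boundary. Then $K_1$ fixes $M\times0$, and its restriction to $M\times[0,\infty)$ defines an element of $G$. This is again a connecting homomorphism, followed by a restriction. We have thus defined homomorphisms
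$$\pi_2\mathcal E\to\pi_1\mathcal D\to G.$$

Let $\widehat h$ be a single compactly supported copy of $h$ in $F\times\widetilde B$. Over $D'$, the section $\sigma_0$ is the restriction of the family $e_p^{-1}\widehat h\,e_p$. Along $\partial D'$ this family is a loop $k_t\in\mathcal D$ of conjugates of $h$. Their supporting disc lies in a half-plane and rotates once about the origin. The image of $\mathrm{sc}(h)$ in $\pi_1\mathcal D$ is represented by $k_tk_0^{-1}$.

Choose the starting point so that the lifts of the support of $k_0$ miss $M\times0$. During the loop, exactly one lifted copy $h_t$ of $h$ crosses $M\times0$. We may therefore take $K_t=h_th_0^{-1}$. The copies $h_0$ and $h_1$ lie on opposite sides of $M\times0$, so the resulting class is $\pm[h]$.

Steps 2 and 3 together give $[h]\in\chi(B)G$. ∎
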